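# A sharp bound for the number of classes of a Q-polynomial association scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Q-polynomial (cometric) association scheme with $d$ classes and first multiplicity $m\ge3$ satisfies $d\le m$. This is sharp for every $m$, and it turns the finiteness theorem of Martin and Williford into an exact bound. We also prove that such a scheme has at least $e^{d/40}$ vertices, which is the dual of Pyber's diameter bound for distance-regular graphs.

## 1. Introduction

Let $V_0,\dots,V_d\subseteq\mathbb R^X$ be the eigenspaces of a symmetric association scheme on a finite set $X$. The scheme is *Q-polynomial* in this ordering if, for every $l$, the space $V_0+\dots+V_l$ is spanned by the entrywise products of at most $l$ members of $V_1$. The number $m=\dim V_1$ is its *first multiplicity*.

Terwilliger [Te] extended this definition to the eigenspaces of any graph. He conjectured that the adjacency algebra of a Q-polynomial graph is closed under entrywise multiplication, so that the graph generates a Q-polynomial scheme. Liu [Li] disproved the conjecture using products. She also showed that a Q-polynomial Cayley graph of $\mathbb Z_{p^n}$ with $d\ge3$ has the eigenspaces of a polygon.

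Behind such classification results lies a basic question that was unresolved even for schemes. Polygons have $m=2$ and unbounded $d$. **How large can $d$ be when $m\ge3$?**

### Previous results

For a distance-regular graph of diameter $D$, Godsil [Go] proved $D\le 3m-4$ for any eigenvalue multiplicity $m\ge3$. When the valency is at least three, Pyber [Py] proved $D\le5\log_2|X|$. Bang, Dubickas, Koolen and Moulton [BDKM] proved the Bannai–Ito conjecture that there are finitely many distance-regular graphs of each valency at least three.

These arguments use shortest paths, which have no counterpart in a general Q-polynomial scheme. For such schemes the following was known.

* Martin and Williford [MW] proved the dual Bannai–Ito conjecture: for each $m\ge3$ there are finitely many Q-polynomial schemes.
* Bannai and Zhao [BZ] classified the case $m=3$.
* For primitive schemes, Hanaki and Ponomarenko [HP] used reduction modulo a prime to bound $|X|$ exponentially in a multiplicity.
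* Greaves and Zhu [GZ] recently proved that the multiplicities are log-concave. This does not bound $d$.

To my knowledge, no polynomial upper bound for $d$ in terms of $m$ was known, and no superpolynomial lower bound for $|X|$ in terms of $d$.

### New results

In all three theorems the scheme is Q-polynomial, with $d$ classes and first multiplicity $m\ge3$. Logarithms are natural.

**Theorem 1.** *We have $d\le m$. Consequently $|X|\le\binom{2m}{m}<4^m$.*

The $m$-cube has $d=m$, so the first bound is sharp for every $m$. The icosahedron and the 24-cell also attain it. The formally dual statement, that the diameter of a distance-regular graph is at most its valency, is false: the dodecahedron has valency 3 and diameter 5.

**Theorem 2.** *We have $d\le 40\log|X|$.*

The cubes show that this is sharp up to the constant.

The scheme embeds in a sphere in $\mathbb R^m$. Its *strength* is the largest $t$ for which the image is a spherical $t$-design. One ingredient of Theorem 1 is a new inequality for the strength.

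**Theorem 3.** *If the strength is $2j-1$, then $(j-1)(d-j)\le m-2$.*

Equality holds for the cubes ($j=2$) and for the 24-cell ($j=3$).

**Corollary 4.**

1. *A Q-polynomial graph with $\dim V_1\ge3$ and entrywise closed adjacency algebra has at most $1+\min\{\dim V_1,\,40\log|X|\}$ distinct eigenvalues.*
2. *Let $X\subset S^{m-1}$, with $m\ge3$, be an $s$-distance set that is a $(2s-2)$-design. Then $s\le m$ and $s\le 40\log|X|$.*

In (1) the adjacency algebra is the Bose–Mesner algebra of a Q-polynomial scheme. In (2) we may assume $s\ge2$, and then $X$ carries an $s$-class Q-polynomial scheme with first multiplicity $m$ [DGS].

The proof of Theorem 1 has three parts. Theorem 3 handles schemes with $X=-X$ (§3). Reduction modulo 2 handles the other rational schemes (§4). Irrational schemes are reduced to the results of §3 (§5). Theorem 2 follows from a lower bound for minors of the eigenmatrix, obtained one prime at a time (§6).

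## 2. Preliminaries

Standard facts about schemes can be found in [BI, Te]. Let $E_l$ be the orthogonal projection onto $V_l$, and put $m_l=\dim V_l$, $G_l=|X|E_l$ and $\Theta=G_1$. The Krein parameters are defined by $G_i\circ G_j=\sum_kq_{ij}^kG_k$, where $\circ$ is the entrywise product.

The vanishing of $q_{ij}^k$ is symmetric in $i,j,k$. The products of members of $V_i$ and $V_j$ span the sum of those $V_k$ with $q_{ij}^k\neq0$. We have $q_{ij}^k=0$ for $k>i+j$, and $q_{ij}^{i+j}\ne0$ for $i+j\le d$. Omitting the customary stars, we write
$$\Theta\circ G_l=b_{l-1}G_{l-1}+a_lG_l+c_{l+1}G_{l+1},\qquad a_l+b_l+c_l=m. \tag{2.1}$$
Here $a_l\ge0$ and $a_0=c_0=b_d=0$, and the other $b_l,c_l$ are positive.

The matrix $\Theta$ takes distinct values $\theta_0=m,\theta_1,\dots,\theta_d$ on the $d+1$ relations. We identify $X$ with a spanning subset of $\mathbb R^m$ whose Gram matrix is $\Theta$. It is a spherical 2-design of radius $\sqrt m$. If $\operatorname{Pol}_l(X)$ denotes the space of restrictions to $X$ of polynomials of degree at most $l$, then
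$$\operatorname{Pol}_l(X)=V_0+\dots+V_l .$$
So $d$ is the least degree in which every function on $X$ can be interpolated. In particular $|X|\le\binom{m+d}{d}$.

We call the scheme *rational* if $\Theta$ is a rational matrix. Either $X=-X$ or $X\cap(-X)=\emptyset$, according to whether $-m$ is one of the $\theta_i$. A *parabolic* is an equivalence relation that is a union of relations of the scheme. It is *nontrivial* if it is neither equality nor $X\times X$.

### Results used

We use the following published results. In each of them $m\ge3$.

**(A)** (Suzuki [S1], completed by Tanaka and Tanaka [TT].) *Let $d\ge5$. The functions constant on the classes of a nontrivial parabolic form either $V_0+V_2+V_4+\cdots$, in which case all $a_l$ vanish, or $V_0+V_d$.*

The $\theta_i$ are the eigenvalues of the tridiagonal matrix in (2.1). If all $a_l$ vanish, they are symmetric about $0$, and so $X=-X$. Hence, if $X\neq-X$, there is at most one nontrivial parabolic. We call its classes *fibres*.

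**(B)** (Suzuki [S2], completed by Ma and Wang [MaW].) *Let $d\ge5$. There are at most two Q-polynomial orderings. A second ordering has one of the forms*
$$\begin{array}{ll}
\text{I: } 0,2,4,\dots,3,1; & \text{II: } 0,d,1,d-1,\dots;\\
\text{III: } 0,d,2,d-2,\dots,d-1,1;\quad & \text{IV: } 0,d-1,2,\dots,1,d.
\end{array}$$

**(C)** ([DGS]; Bannai and Damerell [BD].) *A $d$-distance set $X=-X$ that is a $(2d-1)$-design is a tight design. A tight $t$-design in $S^{m-1}$ with $t\ge8$ has $t=11$ and $m=24$.*

**(D)** (Bannai and Zhao [BZ].) *The Q-polynomial schemes with $m=3$ are those of the tetrahedron, octahedron, cube and icosahedron. In particular they have $d\le3$.*

### Four lemmas

**Lemma 2.1.** *Let $Z\subset\mathbb R^m$ be a finite spanning set with centroid $0$. Suppose $Z$ carries a symmetric scheme with at most $e$ classes whose Bose–Mesner algebra contains the Gram matrix of $Z$. If $\operatorname{Pol}_{e-1}(Z)\ne\mathbb R^Z$, then the scheme is Q-polynomial with $e$ classes and first multiplicity $m$, and the Gram matrix is a multiple of $E_1$.*

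*Proof.* The space $\operatorname{Pol}_l(Z)$ is the column space of the matrix $\big((1+\langle x,y\rangle)^l\big)_{x,y}$, so it is a sum of eigenspaces. These spaces increase strictly until they reach $\mathbb R^Z$, which takes at least $e$ steps. There are at most $e+1$ eigenspaces. Hence there are exactly $e$ steps, each adding one eigenspace. The first step adds the linear functions, which form the column space of the Gram matrix. ∎

Part (iii) of the next lemma is a case of the dismantlability theorem of Martin, Muzychuk and Williford [MMW].

**Lemma 2.2.** *Suppose that $d\ge5$, $X\ne-X$, and there is a nontrivial parabolic.*

*(i) Each fibre has centroid $0$ and spans $\mathbb R^m$.*

*(ii) The scheme induced on a fibre has $\lfloor d/2\rfloor$ classes.*

*(iii) The union of two fibres carries a Q-polynomial scheme with the same $d$ and $m$, and with the restriction of $\Theta$ as its matrix $G_1$.*

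*Proof.* For fibres $Y,Y'$ we have $1_Y-1_{Y'}\in V_d$ by (A). So a polynomial of degree less than $d$ has the same mean on every fibre as on $X$. This gives (i).

Let $s$ be the number of classes in a fibre. Fix $x\in X$ and put $t=\langle x,\cdot\rangle$. Consider $(m-t)\prod(t-\theta_i)^2$, where the product is over the $s$ nontrivial relations inside fibres. It vanishes on the fibre of $x$ and is positive on the other fibres, so $2s+1\ge d$. The product $\prod(t-\theta_i)^2$ over the remaining $d-s$ relations similarly gives $2(d-s)\ge d$. This proves (ii).

Let $x,y$ lie in one fibre and let $z$ range over the other fibres. The indicator that $(x,z)$ and $(y,z)$ lie in prescribed relations agrees there with a polynomial in $z$ of degree at most $2(d-s-1)\le d-1$. So these $z$ are equally distributed among the other fibres.

If $x,y$ lie in different fibres, the relations of $(x,z)$ and $(y,z)$ determine whether $z$ lies in one of those two fibres. Hence $Y\cup Y'$ carries a scheme with at most $d$ classes. Since $1_Y-1_{Y'}$ is orthogonal to all polynomials of degree less than $d$, Lemma 2.1 gives (iii). ∎

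The next lemma is due to Dickie and Suzuki (see [S1]). We include a short proof.

**Lemma 2.3.** *If $a_i=0$ for some $1\le i\le d-1$, then $a_1=0$.*

*Proof.* Fix $g\in V_{i-1}$. For $t,u,v\in V_1$, the hypothesis gives $E_i(uvg)=E_i\big(uE_{i-1}(vg)\big)$. Hence
$$F(t,u,v):=E_{i+1}\big(t\,E_i(uvg)\big)=E_{i+1}\big(tu\,E_{i-1}(vg)\big).$$
The first expression is symmetric in $u,v$ and the second in $t,u$. So $F$ is symmetric in all three arguments.

If $a_1\neq0$, every $f\in V_1$ can be written as $\sum_k u_kv_k$ with $u_k,v_k\in V_1$. Then
$$E_{i+1}(tfg)=\sum_kF(t,u_k,v_k)=\sum_kF(u_k,v_k,t)=E_{i+1}\big(fE_{i-1}(tg)\big)=0 .$$
But the vectors $E_{i+1}(tfg)$ span $V_{i+1}\neq0$, a contradiction. ∎

Each $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, applied entrywise, fixes the relation matrices. It therefore permutes the idempotents: $E_l^\sigma=E_{\pi(l)}$. The permutation $\pi$ preserves the vanishing of Krein parameters, so it is a Q-polynomial ordering. Such an ordering is determined by $\pi(1)$. In particular, if $\Theta$ is rational then so is every $E_l$. This use of (B) follows [MW].

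**Lemma 2.4.** *Let $d\ge5$ and $\Theta^\sigma\ne\Theta$. Then $\pi$ is an involution with $\pi(2)=2$. Either $\pi(1)=d$ (type III), or $\pi(1)=d-1$ and $\pi(d)=d$ (type IV). Every Galois automorphism induces either $\pi$ or the identity.*

*Proof.* By (B), the only Q-polynomial orderings are $\pi$ and the identity. Since $\pi^2\neq\pi$, it follows that $\pi^2$ is the identity. Types I and II are not involutions. ∎

## 3. Odd strength

**Proof of Theorem 3.** Since $X$ is a 2-design, $j\ge2$. With $t=\langle x,\cdot\rangle$, the polynomial $(m-t)\prod_{i\ge1}(t-\theta_i)^2$ vanishes on $X$ and has positive mean on the sphere. So the strength is at most $2d$, and $j\le d$.

We use the Fischer inner product $(f,g)=\big(f(\partial)g\big)(0)$ on real polynomials in $m$ variables. Multiplication by a coordinate is adjoint to differentiation in that coordinate. On forms of degree $j$, put $[f,g]=(f,g)/j!$. The reproducing kernel of this product is $\langle x,y\rangle^j$.

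Let $H$ be the space of harmonic forms of degree $j$. Its orthogonal complement consists of the multiples of $|x|^2$. Its reproducing kernel is
$$K(x,y)=\langle x,y\rangle^j-\kappa|x|^2|y|^2\langle x,y\rangle^{j-2}+\cdots,\qquad \kappa=\frac{j(j-1)}{2(m+2j-4)},$$
where the omitted terms are divisible by $|x|^4|y|^4$. Let $I\subseteq H$ be the subspace vanishing on $X$. Let $P$ be the orthogonal projection of $H$ onto $I$, and let $\mathcal B$ be a basis of $I$ orthonormal for $[\,,]$.

*Step 1: an identity for $I$.* By the design property, the restriction map $\rho:H\to\mathbb R^X$ has image orthogonal to $\operatorname{Pol}_{j-1}(X)$. So its image lies in $V_j$. The matrix $\rho\rho^*=(K(x,y))_{x,y\in X}$ belongs to the Bose–Mesner algebra, and is therefore a positive multiple of $E_j$. Hence $\rho^*\rho$ is a positive multiple of $1-P$.

Thus, for $f,g\in H$, the mean of $fg$ on $X$ is $\lambda[f,(1-P)g]$ for a constant $\lambda>0$. By irreducibility of $H$ under $O(m)$, its mean on the sphere of radius $\sqrt m$ is $\mu[f,g]$ for a constant $\mu$. Let $\tau$ denote the mean on $X$ minus the mean on that sphere. Then
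$$\tau(fg)=(\lambda-\mu)[f,g]-\lambda[f,Pg]\qquad(f,g\in H). \tag{3.1}$$
Also $\tau(fg)=0$ whenever $f,g$ are forms of degree $j$ and one of them is divisible by $|x|^2$.

Since $K(z,z)$ is constant on the sphere, taking traces in (3.1) gives $(\lambda-\mu)\dim H=\lambda\dim I$. If $I=0$, then $\tau$ would vanish on all forms of degree $2j$, contrary to the assumed strength. Therefore $\lambda>\mu$. In terms of kernels, (3.1) reads
$$\lambda\sum_{\psi\in\mathcal B}\psi(x)\psi(y)=(\lambda-\mu)K(x,y)-T(x,y), \tag{3.2}$$
where $T(x,y)=\tau\big(z\mapsto\langle z,x\rangle^j\langle z,y\rangle^j\big)$. This is an identity of polynomials in $x,y\in\mathbb R^m$.

*Step 2: a form of degree $d$.* Choose $0\ne\omega\in V_d$ and put
$$\varphi(\xi)=\sum_{z\in X}\omega(z)\langle z,\xi\rangle^d .$$
This form is nonzero, because $\omega$ is orthogonal to $\operatorname{Pol}_{d-1}(X)$ but not to $\operatorname{Pol}_d(X)$. If $f$ is a form of degree $r\le d$, then $f(\partial)\varphi$ is a multiple of $\sum_z\omega(z)f(z)\langle z,\xi\rangle^{d-r}$. Hence $\varphi$ is harmonic, and $\psi(\partial)\varphi=0$ for all $\psi\in I$.

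Define a linear functional $L$ on polynomials in $(x,y)$ by
$$L\big(f(x)g(y)\big)=\big(f(\partial)\varphi,\;g(\partial)\varphi\big).$$
It vanishes on the ideal generated by $|x|^2$ and $|y|^2$. Euler's identity gives
$$L(\langle x,y\rangle^r)=d(d-1)\cdots(d-r+1)\,\|\varphi\|^2. \tag{3.3}$$

*Step 3: eliminating $T$.* Consider the operator
$$\mathcal D=\sum_{k,l}(\delta_{kl}+x_ly_k-x_ky_l)\frac{\partial^2}{\partial x_k\,\partial y_l}.$$
The matrix $(\partial_{x_k}\partial_{y_l}T)_{k,l}$ is symmetric. Its trace is zero, because $|z|^2=m$ on the sphere and $\tau$ vanishes in degree $2j-2$. Hence $\mathcal DT=0$.

For $\psi\in I$ put $w_k=(\partial_k\psi)(\partial)\varphi$. Then $\sum_k\partial_kw_k=j\,\psi(\partial)\varphi=0$, so
$$L\mathcal D\big(\psi(x)\psi(y)\big)=\sum_k\|w_k\|^2+\sum_{k,l}(\partial_lw_k,\partial_kw_l)=\Big\|\sum_k\xi_kw_k\Big\|^2\ge0 .$$
By (3.2) and $\lambda>\mu$, we conclude that $L(\mathcal DK)\ge0$.

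Write $s=\langle x,y\rangle$. Modulo $|x|^2$ and $|y|^2$,
$$\mathcal Ds^j\equiv j(m+j-1)s^{j-1}-j(j-1)s^j,\qquad \mathcal D\big(|x|^2|y|^2s^{j-2}\big)\equiv4s^{j-1}+4s^j,$$
and the omitted terms of $K$ contribute nothing. Therefore
$$\mathcal DK\equiv\frac{j(m+2j-2)}{m+2j-4}\Big((m+j-3)s^{j-1}-(j-1)s^j\Big).$$
Now (3.3) gives $m+j-3\ge(j-1)(d-j+1)$, which is the assertion. ∎

**Corollary 3.1.** *We have $d\le m$ in each of the following cases:*

*(i) the strength is $2j-1$ with $j<d$;*

*(ii) $X=-X$ and $d\ge5$.*

*Proof.* In case (i), both $j-1$ and $d-j$ are positive integers. Hence
$$d-2=(j-1)+(d-j)-1\le(j-1)(d-j)\le m-2.$$
In case (ii), all odd moments vanish, so the strength is $2j-1$ for some $j\le d$. If $j<d$, use (i). If $j=d$, then (C) gives $d=6$ and $m=24$. ∎

## 4. Reduction modulo 2

Congruence of rows modulo a prime defines a parabolic. This idea was used for primitive schemes in [HP]. We combine it with interpolation over $\mathbb F_2$. Write $\mathbb Z_{(2)}$ for the ring of rationals with odd denominator.

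**Lemma 4.1.** *Suppose a family of functions in $V_0+V_1$ takes values in $\mathbb Z_{(2)}$, and its reductions modulo 2 separate the points of $X$. Then $d\le m$.*

*Proof.* Linear independence modulo 2 implies linear independence over $\mathbb R$. So the reductions, together with $1$, span a space of dimension at most $m+1$. Choose a basis $1,\bar f_1,\dots,\bar f_r$ of this space with each $f_i$ in the family. Then $r\le m$, and $(\bar f_1,\dots,\bar f_r)$ embeds $X$ in $\mathbb F_2^r$.

Every function on $\mathbb F_2^r$ is a multilinear polynomial. Hence the matrix of values on $X$ of the products $\prod_{i\in S}f_i$, for $S\subseteq\{1,\dots,r\}$, has rank $|X|$ modulo 2. It therefore has rank $|X|$ over $\mathbb R$. Thus $\operatorname{Pol}_r(X)=\mathbb R^X$, and $d\le r$. ∎

**Proposition 4.2.** *If the scheme is rational, $X\ne-X$ and $d\ge5$, then $d\le m$.*

*Proof.* Suppose first that there is no nontrivial parabolic. Let $e$ be the least 2-adic valuation of the numbers $\theta_i-m$ with $i\ge1$. For $z\in X$ put
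$$f_z(x)=2^{-e}(\langle x,z\rangle-m)\in\mathbb Z_{(2)} .$$
Write $x\sim y$ if $f_z(x)\equiv f_z(y)\pmod 2$ for all $z$. The set of pairs $(\langle x,z\rangle,\langle y,z\rangle)$, as $z$ varies, depends only on the relation containing $(x,y)$. So $\sim$ is a parabolic. It is not universal, since $f_z(z)=0$ and some $f_z(x)$ is a unit. Hence it is equality, and Lemma 4.1 applies.

Now suppose there is a nontrivial parabolic. By Lemma 2.2(iii), we may assume that there are exactly two fibres, $Y_1$ and $Y_2$. This replacement preserves $d$, $m$ and all the hypotheses.

Let $e$ be the least 2-adic valuation of a nonzero number $\langle x-y,z-z'\rangle$, where $x,y\in X$ are arbitrary and $z,z'$ lie in a common fibre. For such quadruples put
$$\beta(x,y;z,z')=2^{-e}\langle x-y,z-z'\rangle \bmod 2 .$$
Then $\beta$ is not identically zero. Define two equivalence relations on $X$:

* $x\sim y$ if $\beta(x,y;z,z')=0$ for all $z,z'$ in a common fibre;
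* $z\approx z'$ if $z,z'$ lie in a common fibre and $\beta(x,y;z,z')=0$ for all $x,y$.

Consider the set of values of $\langle x-y,\cdot\rangle$ on the fibre of $x$, and its set of values on the other fibre. Each depends only on the relation containing $(x,y)$. So $\sim$ is a parabolic. The same observation, applied to $\langle z-z',\cdot\rangle$, shows that $\approx$ is a parabolic.

Since $\beta\neq0$, the relation $\approx$ strictly refines the fibre relation. By (A), it is equality. For the same reason $\sim$ is not universal, so it is either equality or the fibre relation.

Fix $x_1\in Y_1$ and $x_2\in Y_2$, and suppose that $\sim$ is the fibre relation. Then every $\beta(x,y;\cdot,\cdot)$ is either zero or equal to $\beta(x_1,x_2;\cdot,\cdot)$. Since $\approx$ is equality, the map $z\mapsto\beta(x_1,x_2;z,x_1)$ is an injection from $Y_1$ to $\mathbb F_2$. This is impossible, because $Y_1$ spans $\mathbb R^m$ and $m\ge3$.

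Thus $\sim$ is equality. The functions $x\mapsto2^{-e}\langle x-x_1,z-z'\rangle$ now satisfy the hypothesis of Lemma 4.1. ∎

## 5. Irrational schemes and the proof of Theorem 1

**Proposition 5.1.** *If the scheme is not rational, $X\ne-X$ and $d\ge5$, then $d\le m$.*

*Proof.* Take $\sigma$ and $\pi$ as in Lemma 2.4, and put $\Theta'=\Theta^\sigma=G_{\pi(1)}$.

In type III, applying $\pi$ to $q_{22}^d=0$ gives $q_{22}^1=0$, so $a_2=0$. In type IV, applying $\pi$ to $q_{11}^{d-1}=0$ gives $a_{d-1}=0$. In both cases Lemma 2.3 gives $a_1=0$. Thus
$$\Theta\circ\Theta=mG_0+c_2G_2 . \tag{5.1}$$
The matrix $G_2$ is rational, and the diagonal of (5.1) shows that $c_2$ is rational. Hence
$$\Theta'\circ\Theta'=\Theta\circ\Theta. \tag{5.2}$$
Since $b_2>0$, we have $c_2<m$. So the largest eigenvalue $m|X|$ of $\Theta\circ\Theta$ is simple, with constant eigenvector.

*Claim. Either $d\le m$, or there is a function $\varepsilon:X\to\{\pm1\}$ with*
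$$\Theta'_{xy}=\varepsilon(x)\varepsilon(y)\Theta_{xy}\qquad(x,y\in X). \tag{5.3}$$

*Type IV.* Applying $\pi$ to $q_{12}^d=0$ gives $q_{2d}^{d-1}=0$. By (2.1) and (5.1), the coefficient of $G_{d-1}$ in $c_2G_2\circ G_d$ is $b_{d-1}(a_{d-1}+a_d)$. Hence $a_d=0$ and $c_d=m$.

It follows that $\Theta\circ\Theta'=\Theta\circ G_{d-1}$ has eigenvalue $m|X|$ on $V_d$. Take $0\neq\varepsilon\in V_d$, and let $|\varepsilon|$ be its entrywise absolute value. By (5.2),
$$m|X|\,\varepsilon^{\mathsf T}\varepsilon=\varepsilon^{\mathsf T}(\Theta\circ\Theta')\varepsilon\le|\varepsilon|^{\mathsf T}(\Theta\circ\Theta)|\varepsilon|\le m|X|\,\varepsilon^{\mathsf T}\varepsilon .$$
Equality in the second inequality makes $|\varepsilon|$ constant, and we scale it to be 1. Equality in the first then gives (5.3).

*Type III.* Since $a_0=a_1=a_2=0$, the recurrence (2.1) gives
$$\Big\|\sum_xx^{\otimes r}\Big\|^2=\sum_{x,y}\langle x,y\rangle^r=0\qquad(r=1,3,5).$$
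So the strength is 3, 5, or at least 6. In the first two cases Corollary 3.1(i) gives $d\le m$.

Suppose then that $X$ is a 6-design. Let $x\mapsto x'\in\mathbb R^m$ be the embedding with Gram matrix $\Theta'$. The design conditions say that certain Gegenbauer polynomials, which have rational coefficients, sum to zero over the entries of $\Theta/m$. These conditions are preserved by $\sigma$, so $\{x'\}$ is also a 6-design.

No nonzero quadratic form vanishes on a 4-design. So the matrices $xx^{\mathsf T}$ span the space $\mathcal S$ of real symmetric $m\times m$ matrices. By (5.2), there is a linear isometry $\Phi$ of $\mathcal S$, for the trace inner product, with $\Phi(xx^{\mathsf T})=x'x'^{\mathsf T}$. For $A\in\mathcal S$ we then have
$$x^{\mathsf T}Ax=x'^{\mathsf T}\Phi(A)x'\qquad(x\in X).$$
The spherical means of the first three powers of $x^{\mathsf T}Ax$ are fixed positive multiples of
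$$\operatorname{tr}A,\qquad(\operatorname{tr}A)^2+2\operatorname{tr}A^2,\qquad(\operatorname{tr}A)^3+6\operatorname{tr}A\operatorname{tr}A^2+8\operatorname{tr}A^3 .$$
Since both sets are 6-designs, $\Phi$ preserves $\operatorname{tr}A^3$. As it is also an isometry, polarization shows that it preserves the Jordan product $AB+BA$. Every automorphism of the Jordan algebra $\mathcal S$ is conjugation by an orthogonal matrix $O$. Hence $x'=\varepsilon(x)Ox$ with $\varepsilon(x)=\pm1$, and (5.3) follows. This proves the claim.

*Conclusion.* Assume (5.3). Then $\Theta\circ\Theta'$ is conjugate to $\Theta\circ\Theta$ by $\operatorname{diag}(\varepsilon)$, so $\varepsilon$ spans one of its eigenspaces. Therefore $\varepsilon\varepsilon^{\mathsf T}$ lies in the Bose–Mesner algebra. Since $\Theta'\ne\Theta$, the function $\varepsilon$ is not constant. Its two level sets are thus the fibres, and $\varepsilon\in V_d$.

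Let $Y=\varepsilon^{-1}(1)$. By Lemma 2.2, it carries a scheme with $s=\lfloor d/2\rfloor$ classes. For $x\in Y$ and odd $r<d$,
$$\sum_{y\in X}(\Theta'_{xy})^r=\sum_{y\in X}\varepsilon(y)\langle x,y\rangle^r=0 .$$
Applying $\sigma^{-1}$ gives $\sum_{y\in X}\langle x,y\rangle^r=0$. Adding these two identities and summing over $x\in Y$, we obtain
$$\sum_{y\in Y}y^{\otimes r}=0\qquad\text{for all odd } r<d. \tag{5.4}$$

Put $Z=Y\cup(-Y)$, which is a disjoint union. Give $Z$ the direct product of the scheme on $Y$ with the scheme on two points. This scheme has $2s+1$ classes, and its Bose–Mesner algebra contains the Gram matrix of $Z$.

The function $1_Y-1_{-Y}$ is orthogonal to every even polynomial. By (5.4), it is therefore orthogonal to $\operatorname{Pol}_{2s}(Z)$. Lemma 2.1 shows that $Z$ is Q-polynomial, with $2s+1\ge d$ classes and first multiplicity $m$. Since $Z=-Z$, Corollary 3.1(ii) gives $d\le2s+1\le m$. ∎

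**Proof of Theorem 1.** For $d\ge5$, Corollary 3.1(ii) and Propositions 4.2 and 5.1 cover all cases. If $d\le4$ and $d>m\ge3$, then $m=3$ and $d=4$, which (D) excludes. Finally, $|X|\le\binom{m+d}{d}\le\binom{2m}{m}$. ∎

## 6. Exponentially many vertices

The following arithmetic lemma is in the spirit of Gallagher's larger sieve [Ga] and Bhargava's $p$-orderings [Bh].

**Lemma 6.1.** *Let $x_1,\dots,x_{2h}$ be distinct rationals, and let $w_1,\dots,w_{2h}$ be nonzero rationals. For $0\le l<h$, let $f_l\in\mathbb Q[t]$ have degree $l$. Suppose all the numbers $w_if_l(x_i)$ are integers. For an $h$-subset $S$ of $\{1,\dots,2h\}$ put*
$$D_S=\det\big(w_if_l(x_i)\big)_{i\in S,\ 0\le l<h}.$$
*Then, for a uniformly random $S$,*
$$\mathbb E\log|D_S|\ \ge\ \frac{h-1}{8(2h-1)}\sum_{p<2h}(2h-1-p)\log p,$$
*where the sum is over primes.*

*Proof.* Put $n=2h$. After rescaling the variable, we may assume that the $x_i$ are integers. By Vandermonde's formula,
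$$D_S=\gamma\prod_{i\in S}w_i\prod_{\substack{i<k\\ i,k\in S}}(x_k-x_i),$$
where $\gamma\neq0$ does not depend on $S$. In particular, each $D_S$ is a nonzero integer.

Fix a prime $p$, with valuation $v$. There is a constant $C$ such that, for all $S$,
$$v(D_S)+v(D_{S^c})=C-\operatorname{cut}(S),\qquad\text{where}\quad \operatorname{cut}(S)=\sum_{i\in S,\ k\notin S}v(x_i-x_k).$$
Integrality gives $C\ge\operatorname{cut}(U)$ for every $h$-set $U$. Hence
$$2\,\mathbb E\,v(D_S)\ge\operatorname{cut}(U)-\mathbb E\operatorname{cut}(S). \tag{6.1}$$

A *ball of level $r$* is the set of indices $i$ for which $x_i$ lies in a given residue class modulo $p^r$. Summing over the balls $B$ of all levels $r\ge1$, we have
$$\operatorname{cut}(S)=\sum_B|B\cap S|\,|B\setminus S|.$$
Order the $x_i$ lexicographically by their $p$-adic digits, least significant digit first. Every ball is then an interval. Let $U$ consist of every second index in this order, so that $U$ splits every ball as evenly as possible. The right side of (6.1) equals $\sum_Bg(|B|)$, where
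$$g(b)=\Big\lfloor\frac{b^2}4\Big\rfloor-\binom b2\frac h{n-1}=\frac1{4(n-1)}\begin{cases}b(n-b),&b\text{ even},\\(b-1)(n-b-1),&b\text{ odd}.\end{cases}$$
Thus $g(b)=g(n-b)\ge0$. Moreover,
$$g(b)\ge\frac{(b-1)(h-1)}{4(n-1)}\qquad(0\le b\le h).$$

Choose a ball $B_0$ with more than $h$ elements and with the largest possible level $r\ge0$. Its $p$ sub-balls of level $r+1$ have sizes $n_1,\dots,n_p\le h$. Put $n_0=n-|B_0|<h$. If $r\ge1$, then $B_0$ contributes $g(n_0)$ to the sum. If $r=0$, then $g(n_0)=0$. Since $n_0+\dots+n_p=n$, in either case
$$\sum_Bg(|B|)\ge\sum_{i=0}^pg(n_i)\ge\frac{(h-1)(n-1-p)}{4(n-1)} .$$
Substitute this in (6.1), multiply by $\frac12\log p$, and sum over $p<n$. The other primes contribute nonnegatively to $\mathbb E\log|D_S|$. ∎

**Proof of Theorem 2.** If $d\le202$, then $\log|X|\ge\log(d+1)\ge d/40$. So assume $d\ge203$, and put $h=\lfloor(d+1)/4\rfloor\ge51$.

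Let $k_i$ be the valency of the $i$th relation, let $G_l(i)$ be the value of $G_l$ on that relation, and let $P_i(l)$ be its eigenvalue on $V_l$. The $P_i(l)$ are algebraic integers, and the orthogonality relations give
$$P_i(l)=\frac{k_iG_l(i)}{m_l},\qquad\sum_i\frac{P_i(l)^2}{k_i}=\frac{|X|}{m_l}\le|X|. \tag{6.2}$$

*Step 1.* We find $e\in\{1,2\}$ such that $G_e$ has at least $2h$ distinct entries and, for each $l<h$, the matrix $G_{el}$ is rational and is an entrywise polynomial of degree $l$ in $G_e$.

If the scheme is rational, take $e=1$. Otherwise take $e=2$. Since $G_2$ is a quadratic polynomial in $\Theta$, it has at least $(d+1)/2\ge2h$ distinct entries.

Let $\pi$ be as in Lemma 2.4. From $\pi(2)=2$ and $q_{2i}^{i+2}\ne0$ we get $|\pi(i+2)-\pi(i)|\le2$. Therefore $\pi(2r+1)\ge d-1-2r$.

Let $4l\le d$. The rational matrix $G_2^{\circ l}$ is a linear combination of $G_0,\dots,G_{2l}$ in which $G_{2l}$ occurs. The set of indices that occur is $\pi$-invariant. An odd index less than $2l$ is sent by $\pi$ to an index at least $d+1-2l>2l$, so no odd index occurs. By induction on $l$,
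$$\operatorname{span}\{G_2^{\circ r}:0\le r\le l\}=\operatorname{span}\{G_0,G_2,\dots,G_{2l}\}.$$
Each of these spaces is spanned by rational matrices, so each set $\{0,2,\dots,2l\}$ is $\pi$-invariant. Hence $\pi(2l)=2l$, and $G_{2l}$ is rational. This completes Step 1.

*Step 2.* Choose $2h$ relations on which the values $x_i=G_e(i)$ are distinct. For $l<h$, the numbers $P_i(el)$ are rational algebraic integers, hence integers. By (6.2), they have the form $k_if_l(x_i)$ with $f_l\in\mathbb Q[t]$ of degree $l$. So Lemma 6.1 applies with $w_i=k_i$.

To bound $D_S$ from above, divide row $i$ by $\sqrt{k_i}$ and apply Hadamard's inequality to the columns. By (6.2) and the inequality of arithmetic and geometric means,
$$|D_S|\le|X|^{h/2}\prod_{i\in S}\sqrt{k_i}\le\Big(\frac{|X|}{\sqrt h}\Big)^h .$$
Put $N=2h-1$ and $\vartheta(t)=\sum_{p\le t}\log p$. The sum over primes in Lemma 6.1 equals $\int_0^N\vartheta(t)\,dt$. Therefore
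$$\log|X|\ge\tfrac12\log h+\frac{h-1}{8hN}\int_0^N\vartheta(t)\,dt .$$

Rosser and Schoenfeld [RS, (3.16) and Theorem 10] proved that $\vartheta(t)>t(1-1/\log t)$ for $t\ge41$, and that $\vartheta(t)>0.84\,t$ for $t\ge101$. The first estimate gives $\vartheta(t)>0.73\,t$ for $t\ge41$. Since $N\ge101$, the integral is at least $0.42N^2-1175$. Using $h\ge51$ and $h\ge(d-2)/4$, we conclude that
$$\log|X|\ge\tfrac12\log h+0.105\,h-0.16-\frac{74}h\ge0.105\,h+0.3\ge\frac d{40}. \qquad∎$$

## 7. Concluding remarks

We have not classified the schemes with $d=m$, and we have not optimized the constant 40.

The quantities $d$, $m$ and $\log|X|$ are all additive under Liu's product constructions. So the inequalities of Theorems 1 and 2 pass from the factors to the product, and in particular they hold for her counterexamples to Terwilliger's conjecture. Our proofs use entrywise closure in an essential way. We do not know whether $d\le\dim V_1$ holds for every Q-polynomial graph with $\dim V_1\ge3$.
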